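# The Chen–Chvátal conjecture holds for all sufficiently large graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Chvátal conjectured that every metric space on $n$ points has at least $n$ lines or a line containing all its points. The conjecture has been open even for graph metrics, where the best lower bound was $\Omega(n^{2/3})$. We prove that every connected bridgeless graph on $n$ vertices has $\Omega(n^{36/35})$ lines. This proves the conjecture for all sufficiently large graphs. It also proves that only finitely many bridgeless graphs have fewer lines than vertices. In the other direction, we construct graphs with $O(n^{8/7})$ lines, none containing all the vertices. This disproves the conjectured lower bound $\Omega(n^{4/3})$.

## 1. Introduction

In a metric space, write $[x_1\dots x_k]$ if $d(x_1,x_k)=\sum_{i<k} d(x_i,x_{i+1})$. Repeated points are allowed. Three points are *collinear* if they can be ordered so that $[xyz]$. The *line* $L(a,b)$ *generated* by distinct points $a,b$ is the set of points collinear with them. A line is *universal* if it contains every point.

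A noncollinear set of $n$ points in the plane determines at least $n$ lines. Chen and Chvátal [5] conjectured that the same holds for every $n$-point metric space ($n\ge2$) with no universal line. The case of connected graphs with the shortest-path metric is the main subject of Chvátal's survey [7, Conjecture 2].

**Previous results.** For graphs with no universal line, Chiniforooshan and Chvátal [6] proved a lower bound of $\Omega(n^{2/7})$ lines. Aboulker, Chen, Huzhang, Kapadia and Supko [1] improved it to $\Omega(n^{4/7})$. The best bound so far, $\Omega(n^{2/3})$, is due to Huang [8] and holds in all metric spaces. The conjecture is known for several classes of graphs, including chordal graphs [4], distance-hereditary graphs [2], locally connected graphs [10], and graphs of diameter two or three (see [7, 9, 11]).

Two stronger conjectures have been made. A bridge generates a universal line, and Aboulker, Matamala, Rochet and Zamora conjectured in particular that only finitely many bridgeless graphs have fewer lines than vertices ([3]; see also [9]). It was also conjectured that graphs with no universal line have $\Omega(n^{4/3})$ lines [7, Conjecture 3]. This is true, and tight, for bounded diameter [1, 6].

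**New results.** All graphs are finite, simple and connected, with at least two vertices.

**Theorem 1.** There is an absolute constant $c>0$ such that every bridgeless graph on $n$ vertices has at least $c\,n^{36/35}$ lines. In particular, this holds for every graph with no universal line.

**Corollary.** The Chen–Chvátal conjecture holds for all sufficiently large graphs. Only finitely many bridgeless graphs have fewer lines than vertices.

**Theorem 2.** For infinitely many $n$ there is a graph on $n$ vertices with no universal line and $O(n^{8/7})$ lines.

We do not settle the conjecture for the finitely many remaining graphs, or for general metric spaces. The optimal exponent in Theorem 1 lies between $36/35$ and $8/7$.

**Outline.** Let $m$ be the number of lines. A root vertex divides a graph into chains that we call strands. Section 3 finds a root for which $O(m^{2/3})$ strands cover $n/8$ vertices. Section 4 shows that, apart from $O(m^{17/18})$ vertices, these strands consist of paths of degree-two vertices. In a bridgeless graph, the number of lines contributed by each such path is quadratic in its length, and no line is contributed twice. This gives $n=O(m^{35/36})$. Section 5 proves Theorem 2.

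## 2. Pairs that generate the same line

Throughout, $G$ has $n$ vertices and $m$ lines, and implied constants are absolute. A *geodesic* is a shortest path. We use two rules without comment: terms may be deleted from $[x_1\dots x_k]$, and $[\dots xy\dots]$ together with $[xzy]$ gives $[\dots xzy\dots]$.

Define the *interval* and the *cone*
$$I(a,b)=\{x:[axb]\},\qquad C(a,b)=\{x:[abx]\}.$$
Then $L(a,b)=C(b,a)\cup I(a,b)\cup C(a,b)$. A pair $ab$ is *long* if $d(a,b)\ge2$, and *full* if $L(a,b)=I(a,b)$. A *terminal* of a line is an end of a pair that generates it.

We need two facts. The first is the only external result used.

**(F1)** Every metric space on $s$ points with nonzero distances in $\{1,2\}$ has $\Omega(s^{4/3})$ lines [6, Theorem 3]. The lines of a subspace are traces of lines of the whole space. So any set of vertices with pairwise distances at most 2 has size $O(m^{3/4})$. In particular, $G$ has $O(nm^{3/4})$ edges.

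**(F2)** Suppose that $x_1,\dots,x_k\ne v$ and $[x_ivx_j]$ for all $i\ne j$. Then no three of the $x_i$ are collinear, since their distances satisfy the triangle inequalities strictly (compare [8]). Hence $\binom k2\le m$.

The next lemma is our main tool, and it is special to graphs. A related cut-vertex lemma for chordal graphs appears in [4].

**Lemma 1.** Let $ab$ be a long pair generating $L$.

1. No vertex of $C(a,b)$ other than $b$ has a neighbour in $L\setminus C(a,b)$.
2. If $v$ is a terminal of $L$, $x\in L$, and exactly one of $v,x$ lies in $C(a,b)$, then $[vbx]$.

*Proof.* (1) The function $d(a,\cdot)-d(b,\cdot)$ equals $d(a,b)$ on $C(a,b)$ and $-d(a,b)$ on $C(b,a)$. It changes by at most 2 along an edge, so no edge joins the two cones. If $x\in C(a,b)$ has a neighbour in $I(a,b)\setminus\{b\}$, then $d(a,x)\le d(a,b)$, so $x=b$.

(2) Let $vv'$ generate $L$. Some geodesic from $v$ to $x$ lies inside $L$: if $[vv'x]$, take one through $v'$, and otherwise take any. By (1), it passes through $b$. ∎

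Pairs generating the same line were classified for general metric spaces in [1, 8]. For long pairs in graphs, the classification takes the following form.

**Lemma 2.** Let two long pairs generate the same line. Either their ends lie on a common geodesic, or both pairs are full and the ends of each lie strictly between the ends of the other.

*Proof.* Call the pairs $ab$ and $a'b'$. Suppose first that an end of one lies in a cone of the other, say $b'\in C(a,b)$.

- If $a'\in C(b,a)$, then Lemma 1(2) gives $[a'bb']$, so $[a'abb']$.
- If $a'\in I(a,b)$, then $[aa'bb']$.
- If $a'\in C(a,b)$, then $[a'ab']$ fails, because the route through $b$ is shorter. As $a\in L(a',b')$, we obtain $[aba'b']$ or $[abb'a']$.

Otherwise the ends of each pair lie strictly between the ends of the other. A vertex $x\in C(a,b)\setminus\{b\}$ would satisfy $[a'bx]$ and $[b'bx]$. Since also $[a'bb']$, (F2) would give $x\notin L(a',b')$. So there is no such $x$, and by symmetry both pairs are full. ∎

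**Lemma 3.** Each line is generated by $O(m^{3/4})$ long full pairs.

*Proof.* Let $L$ be generated by $t$ such pairs. Two points of $I(a,b)$ are at distance at most $d(a,b)$, so all these pairs have the same length $D$, the diameter of $L$. They are disjoint, since $b$ is the only point of $I(a,b)$ at distance $d(a,b)$ from $a$. Let $X$ be their union and let $x^*$ be the partner of $x\in X$. Then $[xyx^*]$ for all $y\in L$.

If $D=2$, apply (F1). Suppose $D\ge3$, and let $\mathcal Q$ consist of the pairs $uv$ in $X$ with $D/2\le d(u,v)<D$. These pairs are long, and $|\mathcal Q|\ge\binom t2$.

Suppose $x\in X$ lies strictly between the ends of $uv\in\mathcal Q$. The triangle $x^*,u,v$ has perimeter $2D$ and all its sides are shorter than $D$, so $x^*\notin L(u,v)$. On the other hand, $x^*\in L(x,y)$ for every $y\in X\setminus\{x\}$.

Thus, if distinct pairs of $\mathcal Q$ generate the same line, no end of either is strictly between the ends of the other. By Lemma 2 they can be written as $uv,xy$ with $[uvxy]$. Since $d(u,y)\le D$, we get $x=v$ and $y=u^*$. Each line is therefore generated by at most three pairs of $\mathcal Q$, and $t=O(\sqrt m)$. ∎

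## 3. Few strands cover many vertices

For a root $r$, define a partial order by $x\le y$ if $[rxy]$. Let
$$\Gamma_r(x)=I(r,x)\cup C(r,x)$$
be the set of vertices comparable with $x$. An *$r$-strand* is an equivalence class of the relation $\Gamma_r(x)=\Gamma_r(y)$. Every strand is a chain.

**Lemma 4.** If a long pair $rx$ generates $L$, then $\Gamma_r(x)\setminus\{r\}$ is the component of $G[L]-r$ containing $x$. If a long pair $ry$ also generates $L$, then either $x,y$ lie in the same $r$-strand or $[xry]$.

*Proof.* The set $\Gamma_r(x)\setminus\{r\}$ is connected. The rest of $L\setminus\{r\}$ is $C(x,r)\setminus\{r\}$, and by Lemma 1(1) no edge joins these two sets. Both assertions follow. ∎

Fix an integer $w$ with $1\le w\le n$. Call $ab$ *thin* if the $a$-strand containing $b$ and the $b$-strand containing $a$ each have at most $w$ vertices.

**Lemma 5.** Fix a vertex $o$ and a line $L$. Let $F$ be the set of long, thin, non-full pairs $ab$ that generate $L$ and satisfy
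$$d(a,b)\ge\max\{d(o,a),d(o,b)\}.\tag{1}$$
Then $|F|=O(w\sqrt m+w^{3/2}\sqrt n)$.

*Proof.* **Step 1: reduction to one geodesic.** By Lemma 4 and (F2), the partners in $F$ of a vertex $v$ lie in $O(\sqrt m)$ $v$-strands. Hence each vertex belongs to $O(w\sqrt m)$ pairs of $F$.

Let $ab$ be a shortest pair in $F$, and let $uv\in F$ be disjoint from it. By Lemma 2 the four ends lie on a geodesic. The two corresponding segments overlap: otherwise, after renaming, we have $[abuv]$, and (1) gives
$$d(a,v)>d(a,b)+d(u,v)\ge d(a,o)+d(o,v).$$
Since $ab$ is shortest, $a$ or $b$ lies strictly between $u$ and $v$. By symmetry, it suffices to prove $|F'|=O(w^{3/2}\sqrt n)$, where $F'$ consists of the pairs of $F$ having $b$ strictly between their ends.

Each pair of $F'$ has exactly one end in $C(a,b)$. Call it a *right end*, and call the other a *left end*. Lemma 1(2) gives $[ubv]$ for every left end $u$ and every right end $v$.

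Let $v,v'$ be right ends with $d(b,v)\le d(b,v')$, and let $uv\in F'$. The points $u,v,v'$ are collinear, and $[vuv']$ fails because the route through $b$ is shorter. Hence $[uvv']$, and so $[bvv']$. The same argument applies to left ends. Thus all the ends lie on one geodesic, with left and right ends on opposite sides of $b$. (Huang [8] obtains a similar ordering of interlocking pairs.)

**Step 2.** *If $uv\in F'$, $v'$ is a right end beyond the right end $v$, and $I(u,v')\subseteq L$, then $v$ and $v'$ lie in the same $u$-strand.*

We have $C(u,v')\subseteq C(u,v)\subseteq L$. So $\Gamma_u(v')\setminus\{u\}$ is a connected subset of $L\setminus\{u\}$ containing $v$. Lemma 4 gives $\Gamma_u(v')\subseteq\Gamma_u(v)$.

Conversely, $I(u,v)\subseteq I(u,v')$, so it remains to consider $x\in C(u,v)$. Choose $u'v'\in F'$. Lemma 1(2) gives $[u'vx]$, which rules out $[v'u'x]$. As $x\in L(u',v')$, two cases remain. If $[u'xv']$, then $[vxv']$, and so $[uxv']$. If $[u'v'x]$, then Lemma 1(2) gives $[uv'x]$. In both cases $x\in\Gamma_u(v')$.

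**Step 3: disjoint detours.** List the right ends by increasing distance from $b$. Let $v_1,\dots,v_t$ be those in positions $1,w+1,2w+1,\dots$, and choose pairs $u_iv_i\in F'$. By Lemma 4, the partners in $F'$ of a right end $v$ lie in one $v$-strand, so there are at most $w$ of them. Hence $|F'|\le tw^2$.

For $i<t$, put $Z_i=I(u_i,v_{i+1})\setminus L$. This set is nonempty, since otherwise Step 2 would put $w+1$ right ends in the $u_i$-strand of $v_i$. Because $I(u_{i+1},v_{i+1})\subseteq L$, it follows that $u_i$ is farther from $b$ than $u_{i+1}$. Thus
$$[u_1\dots u_t\,b\,v_1\dots v_t].$$

The sets $Z_i$ are disjoint. Indeed, if $z\in Z_i\cap Z_j$ with $i<j$, then
$$\begin{aligned}
\big(d(u_i,z)+d(z,v_{j+1})\big)+\big(d(u_j,z)+d(z,v_{i+1})\big)
&=d(u_i,v_{i+1})+d(u_j,v_{j+1})\\
&=d(u_i,v_{j+1})+d(u_j,v_{i+1}).
\end{aligned}$$
Both triangle inequalities are therefore tight. So $z\in I(u_j,v_{i+1})\subseteq I(u_j,v_j)\subseteq L$, a contradiction.

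Next, take a geodesic $Q$ from $u_i$ to $v_{i+1}$ that meets $Z_i$. We claim that every $y\in Q$ with
$$d(u_i,b)\le d(u_i,y)\le d(u_i,v_i)$$
lies outside $L$. Suppose $y\in L$. If $y\in C(u_i,v_i)$, the upper bound forces $y=v_i$. If $y\in C(v_i,u_i)$, then Lemma 1(2) gives $[yu_iv_{i+1}]$, which forces $y=u_i$. So in all cases $y\in I(u_i,v_i)$. Since $d(y,v_{i+1})\le d(u_{i+1},v_{i+1})$, the symmetric argument gives $y\in I(u_{i+1},v_{i+1})$. Then the parts of $Q$ before and after $y$ both lie in $L$, a contradiction.

Hence $|Z_i|\ge d(b,v_i)\ge(i-1)w$. Summing gives $n\ge w(t-1)(t-2)/2$. So $t=O(\sqrt{n/w})$ and $|F'|=O(w^{3/2}\sqrt n)$. ∎

**Proposition 6.** If $n$ is sufficiently large and $m\le n^{11/10}$, then for some root $r$ there are $O(m^{2/3})$ $r$-strands that together contain at least $n/8$ vertices.

*Proof.* In each triple of vertices, choose a longest side. By averaging over the opposite vertex, there is an $o$ for which at least $\binom n3/n=(1/6-o(1))n^2$ pairs satisfy (1).

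Take $w=\lceil\varepsilon nm^{-2/3}\rceil$, where $\varepsilon>0$ is a small absolute constant. By (F1), Lemma 3 and Lemma 5, the number of thin pairs satisfying (1) is
$$O\big(nm^{3/4}+m^{7/4}+wm^{3/2}+mw^{3/2}\sqrt n\big)=o(n^2)+O(\varepsilon^{3/2}n^2).$$
For suitable $\varepsilon$, at least $n^2/8$ pairs are therefore not thin. So for some $r$, at least $n/8$ vertices lie in $r$-strands of size greater than $w$. There are at most $n/w=O(m^{2/3})$ such strands. ∎

## 4. Counting the vertices on the strands

Fix a root $r$ and a family of $p$ of its strands. The *depth* of a vertex is its distance from $r$. Write $\Gamma=\Gamma_r$, and write $\Gamma(S)$ for its common value on a strand $S$. Transitivity gives
$$x\le z\le y\quad\Longrightarrow\quad\Gamma(z)\subseteq\Gamma(x)\cup\Gamma(y).\tag{2}$$

A *gap* is a pair of consecutive elements of a strand that are not adjacent in $G$. A *branch vertex* is a strand vertex with a neighbour of the same depth. We count gaps, then branch vertices, then the remaining vertices.

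**Lemma 7.** Let $a<b$ and $a'<b'$ be long pairs generating the same line. If $a$ and $a'$ are incomparable, then $[baa'b']$.

*Proof.* We have $r\in C(b,a)$. If $a'\notin C(b,a)$, then Lemma 1(2) gives $a\le a'$. Hence $a'\in C(b,a)$, and symmetrically $a\in C(b',a')$. If $b\notin C(b',a')$, then Lemma 1(2) gives $[aa'b]$, contradicting $[baa']$. So $[ba'b']$, and the result follows. ∎

**Lemma 8.** The $p$ strands have $O(p+\sqrt{pm})$ gaps in total.

*Proof.* For each gap $s<s'$ of a strand $S$, choose $y$ with $s<y<s'$. There is a second vertex $\tilde y\in I(s,s')$ at the depth of $y$. Otherwise every geodesic from $s$ to $s'$ would contain $y$. Then $y$ would be comparable with all of $\Gamma(S)$, and (2) would give $y\in S$.

Consider the pairs $a<b$ of chosen vertices from two gaps of the same strand $S$. We show that all these pairs generate distinct lines. Pick $\sigma\in S$ with $a<\sigma<b$. The pair $ab$ is long. Also $d(a,b)=d(a,\tilde b)$ and $d(b,\tilde b)\le2d(\sigma,b)<2d(a,b)$. Hence $\tilde b\notin L(a,b)$, and similarly $\tilde a\notin L(a,b)$.

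Suppose a pair $a'<b'$ of this kind, coming from a strand $S'$, generates the same line $L$.

If $a,a'$ are incomparable, then $[baa'b']$ by Lemma 7. Let $\beta=\max S$. Lemma 1(2) gives $[\beta ab']$. Hence $[\beta\,\tilde b\,a\,a'\,b']$ and $\tilde b\in L$, a contradiction.

So $a,a'$ are comparable. By (2), $a'\in\Gamma(a)\subseteq\Gamma(S)$, and therefore $\sigma\in\Gamma(a')\subseteq\Gamma(S')$. If $\sigma\le\min S'$, then $\tilde a<a'$ and $\tilde a\in L$. If $\sigma\ge\max S'$, then $\tilde b>b'$ and $\tilde b\in L$. Both are impossible, so (2) gives $\Gamma(S)\subseteq\Gamma(S')$. By symmetry $S=S'$. Now $a<a'$ would again give $\tilde a<a'$. By symmetry $a=a'$, and likewise $b=b'$.

If $S$ has $g_S$ gaps, we have shown that $\sum_S\binom{g_S}{2}\le m$. The Cauchy–Schwarz inequality completes the proof. ∎

**Lemma 9.** The $p$ strands have $O(p+m^{1/2}p^{2/3})$ branch vertices in total.

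*Proof.* For each branch vertex $s$, choose a neighbour $\hat s$ of the same depth. A *span* is a pair $a<b$ of branch vertices of one strand that has another branch vertex of that strand strictly between its ends. A span is *shared* if another span generates the same line.

**Step 1: the structure of shared spans.** If $y$ is comparable with $s$, then $d(\hat s,y)-d(s,y)$ equals 0 when $y$ is comparable with $\hat s$, and equals 1 otherwise. This difference is therefore constant on any strand comparable with $s$, and it equals 1 on the strand of $s$. So for $a<b$ in one strand:

- if $s\le a$ or $s\ge b$, then $\hat s\in L(a,b)$;
- if $a<s<b$ and $s$ lies in that strand, then $\hat s\notin L(a,b)$.

Let spans $ab$ in $S$ and $a'b'$ in $S'$ generate the same line. If $a,a'$ are comparable, then all of $S$ is comparable with all of $S'$. By the two observations, every branch vertex of $S$ strictly between $a,b$ is strictly between $a',b'$, and the same holds with the roles exchanged. Now (2) gives $S=S'$, and the spans coincide. Hence distinct spans with the same line lie in different strands, and by Lemma 7 they satisfy
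$$[baa'b'].\tag{3}$$

We claim that if $ab$ is shared and $s$ is a branch vertex of its strand with $a<s<b$, then
$$d(\hat s,\hat b)>d(s,b).\tag{4}$$
Take $a'b'$ as in (3). Since $\hat b\in C(a,b)$, Lemma 1(2) gives
$$d(\hat b,b')=1+d(b,s)+d(s,b').$$
If (4) failed, we would have $d(\hat s,b')\ge1+d(s,b')$. This gives $[\hat s\,s\,a'\,b']$, so $\hat s\in L(a',b')=L(a,b)$, a contradiction.

**Step 2: selecting vertices.** Let $N$ be the number of branch vertices, and put $K=\lfloor N/(6p)\rfloor$. We may assume $K\ge100$, since otherwise $N=O(p)$. It suffices to prove
$$K=O(m^{1/2}p^{-1/3}).\tag{5}$$
In particular, we are done if $m=\Omega(pK^2)$.

Divide the branch vertices of each strand into groups of $3K$ consecutive ones, leaving fewer than $3K$ over. There are at least $p$ groups. Split each group by increasing depth into its first, middle and last thirds. Call a middle vertex $b$ *good* if some span $ab$, with $a$ in the first third of its group, is shared.

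Each middle vertex that is not good is the deeper end of at least $K-1$ unshared spans. So either $m=\Omega(pK^2)$, or at least $p/2$ groups each have at least $K/2$ good vertices. Assume the latter.

In each such group, *mark* the 4th, 8th, 12th, … good vertices. The group then has at least $\lfloor K/8\rfloor$ marked vertices. They are at distance at least 4 from each other and from the first third. By (4), marked vertices $s<t$ of one group satisfy
$$d(\hat s,\hat t)>d(s,t).\tag{6}$$

These groups contain at least $pK^2/2$ spans running from the first third of a group to its last third. Some line is generated by $\mu\ge pK^2/(2m)$ of them, say $a_ib_i$ for $1\le i\le\mu$. If $\mu=1$ we are done, so assume $\mu\ge2$. Let $M_i$ be the set of marked vertices in the group of $a_ib_i$. By (3),
$$[s\,a_i\,a_j\,y]\qquad\text{for } s\in M_i,\ y\in M_j,\ i\ne j.\tag{7}$$

**Step 3: many new lines.** Marked vertices in $\bigcup M_i$ are at mutual distance at least 4, so their chosen neighbours are distinct. Replacing three vertices by neighbours changes the excess $d(x,y)+d(y,z)-d(x,z)$ by at most 6.

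By (7), marked vertices from three different sets $M_i$ have excess at least 8 in every order. For $s<t$ in $M_i$ and $y\in M_j$ with $j\ne i$, the excess is at least 8 unless $s$ is in the middle. Therefore:

- **(a)** the chosen neighbours of vertices from three different sets $M_i$ are not collinear;
- **(b)** for $s,t,y$ as above, if $\hat s,\hat t,\hat y$ are collinear, then $[\hat t\,\hat s\,\hat y]$.

Consider a family of pairs $\hat s\hat y$, each with $s,y$ in different sets $M_i$, that all generate one line. By (a), they all use the same two sets, say $M_i$ and $M_j$. Let $z$ be the deepest vertex of $M_j$ that is used.

Suppose $s<t$ in $M_i$ are used, and let $\hat t\hat y$ be a pair of the family. By (b), we have $[\hat t\,\hat s\,\hat y]$ and $[\hat t\,\hat y\,\hat z]$; the latter is trivial if $y=z$. Hence $[\hat t\,\hat s\,\hat z]$, and (6) and (7) give
$$d(\hat t,\hat z)-d(\hat s,\hat z)>d(s,t)=d(t,z)-d(s,z).$$
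So the integer $d(\hat s,\hat z)-d(s,z)$, which lies in $[-2,2]$, strictly increases along the used vertices $s$ of $M_i$. At most five vertices of $M_i$ are therefore used. The same holds for $M_j$, so the family has at most 25 pairs.

It follows that
$$m\ge\frac1{25}\binom\mu2\lfloor K/8\rfloor^2=\Omega\!\left(\frac{p^2K^6}{m^2}\right),$$
which is (5). ∎

The next lemma is the only place where we use the absence of bridges.

**Lemma 10.** Let $G$ be bridgeless. Any $q$ vertex-disjoint geodesics consisting of vertices of degree two contain $O(q+\sqrt{qm})$ vertices in total.

*Proof.* Let $T=v_0\dots v_k$ be one of these geodesics. Consider a pair $v_iv_j$ with $i\ge1$ and $i+2\le j\le k-1$. It is long. It is not full, since its line $L$ contains $v_{j+1}$. We claim that every terminal of $L$ lies in $I(v_i,v_j)$.

Since $G$ is bridgeless, $T$ lies on a cycle. Let $Z$ be the cycle formed by $T$ and a shortest $v_0$–$v_k$ path in $G-E(T)$. Distances from a vertex of $T$ to vertices of $Z$ are the same in $Z$ as in $G$, because $T$ is a geodesic and can be left only at its ends.

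Let $y$ be reached from $v_i$ by $\lfloor|Z|/2\rfloor$ steps along $Z$ in the direction of $v_j$. Then
$$y\in C(v_i,v_j)\qquad\text{and}\qquad d(y,v_{i-1})\le d(y,v_i).$$
Suppose a terminal $x\ne v_i$ lies in $C(v_j,v_i)$. As $v_i$ has degree two, we have $[v_iv_{i-1}x]$. Lemma 1(2) gives $[yv_ix]$, so $[yv_iv_{i-1}]$, a contradiction. The other cone is symmetric, and the claim follows.

If two pairs of this kind generate the same line, then by Lemma 2 they lie on a common geodesic. By the claim, each lies in the interval of the other, so they coincide. Hence $\sum\binom{|T|-3}{2}\le m$, where the sum is over the given geodesics with at least three vertices. Now apply the Cauchy–Schwarz inequality. ∎

**Proof of Theorem 1.** We may assume that $n$ is large and $m\le n^{11/10}$. Take the $p=O(m^{2/3})$ strands given by Proposition 6. Call one of their vertices *special* if it is first or last in its strand, an end of a gap, or a branch vertex. By Lemmas 8 and 9, the number of special vertices is
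$$q=O\big(p+\sqrt{pm}+m^{1/2}p^{2/3}\big)=O(m^{17/18}).$$

Let $s$ be a non-special vertex of these strands. It is adjacent to its predecessor $s^-$ and its successor $s^+$ in the strand. Any neighbour of $s$ has the depth of $s^-$ or of $s^+$. That neighbour is comparable with $s$, hence with both $s^-$ and $s^+$, so it equals one of them. Thus $s$ has degree two.

The non-special vertices therefore form at most $q$ disjoint geodesics of degree-two vertices. By Lemma 10,
$$n/8\le q+O(q+\sqrt{qm})=O(m^{35/36}).\qquad∎$$

## 5. Graphs with few lines

Xiaomin Chen observed that many cycles glued at one vertex can give $\Theta(n^{4/3})$ lines (see [7]). We replace the cycles by pieces with subquadratically many lines.

Let $\ell$ be a positive even integer. A *tower* has vertices $(c,h)$, where $c\in\mathbb Z_4$ is the *column* and $h\in\{0,\dots,\ell^3\}$ is the *height*. Its edges are:

- vertical edges from $(c,h)$ to $(c,h+1)$;
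- horizontal edges from $(c,h)$ to $(c\pm1,h)$ whenever $\ell\mid h$;
- horizontal edges from $(c,h)$ to $(c+2,h)$ whenever $2\ell\mid h$.

Let $G$ consist of $\ell^4$ disjoint towers and a vertex $o$ adjacent to all vertices of height 0. Then $n=\Theta(\ell^7)$. The bottom of each tower is a clique, so geodesics between vertices of one tower stay in that tower.

For $u,v$ in one tower, put $\eta(u,v)=d(u,v)-|h(u)-h(v)|$. Then $\eta(u,v)=0$ exactly when $u,v$ are in the same column. Also $\eta(u,v)=1$ exactly when their columns are joined by a horizontal edge at a height between $h(u)$ and $h(v)$, inclusive.

**Pairs not within one tower.** If $a,b$ lie in different towers, then $L(a,b)$ consists of $o$ and the columns of $a$ and $b$. The line $L(o,a)$ consists of the column of $a$ and all vertices outside its tower. These pairs give $O(\ell^8)$ lines, none of them universal.

It also follows that, for $a,b$ in one tower, $L(a,b)$ contains all vertices outside the tower if $a,b$ share a column, and none of them otherwise.

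**Pairs within one tower.** Call a pair *far* if its distance exceeds $2\ell+1$. A tower has $O(\ell^4)$ pairs that are not far.

Two vertices whose heights lie strictly between the same two consecutive multiples of $2\ell$ are not far. So every far pair has $\eta\le1$.

Let $ab$ be far and let $z$ lie in the same tower. Then $a,b,z$ are collinear exactly when they can be ordered as $u,v,x$ so that
$$h(u),h(v),h(x)\text{ is monotone}\quad\text{and}\quad\eta(u,v)+\eta(v,x)=\eta(u,x)\le1.\tag{8}$$
Clearly (8) implies $[uvx]$. Conversely, if $[uvx]$, then $ux$ is far, so $\eta(u,x)\le1$. Non-monotone heights would contribute at least 2 to $\eta(u,x)$, so (8) holds.

Partition the tower into $O(\ell^2)$ *cells*. Each vertex of height divisible by $\ell$ is a cell. Each run of $\ell-1$ vertices between two consecutive such vertices of a column is also a cell. For $u,v$ in different cells, the two cells determine $\min\{\eta(u,v),2\}$. When $\eta(u,v)\le1$, they also determine the sign of $h(u)-h(v)$.

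By (8), the line of a far pair $ab$ contains the cells of $a$ and $b$. Whether it contains any other vertex $z$ of the tower depends only on the cells of $a,b,z$. So the line is determined by the cells of $a$ and $b$, and the far pairs of a tower give $O(\ell^4)$ lines.

Summing over the $\ell^4$ towers, $G$ has $O(\ell^8)=O(n^{8/7})$ lines.

**No line is universal.** It remains to check pairs $ab$ within one tower.

Suppose $ab$ is long and its line is universal. As $o\notin I(a,b)$, we may assume $o\in C(a,b)$. By Lemma 1(1), $b$ separates $o$ from $a$. This is impossible, since $G-b$ is connected.

If $ab$ is a horizontal edge, its line misses $o$.

Finally, let $ab$ be a vertical edge in column $c$. It lies between two consecutive multiples of $\ell$, exactly one of which is divisible by $2\ell$. Measure positions in this range of heights from that multiple. For $0\le\alpha,\beta\le\ell$, the distance from position $\alpha$ in column $c$ to position $\beta$ in column $c+2$ is
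$$\min\{\alpha+\beta+1,\ 2\ell-\alpha-\beta+2\}.$$
If $a,b$ have positions $\alpha,\alpha+1$, then the vertex with $\beta=\ell-\alpha$ is at distance $\ell+1$ from both. It therefore lies outside $L(a,b)$. This proves Theorem 2. ∎
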